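# The Wulff Shape of a Three-Dimensional Crystal from a Model without a Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ ions that may take any positions in space. They have hard cores, unlike ions stick on contact, and weak interactions of unrestricted range may be added. We show that the number of contacts is at most $3N-3N^{2/3}$, with equality only for a cube of rock salt. For weak attractive or Coulomb interactions we obtain the ground state energy up to $o(N^{2/3})$, with an explicit surface energy density. Ground states converge to a single crystal with the Wulff shape.

## 1. Introduction

The subject of this article is the surface energy and equilibrium shape of a three-dimensional crystal, derived from a particle model in which no lattice is prescribed. The main tool is a bond count based on optimal transport of the Gaussian measure.

A *configuration* is a finite set $X\subset\mathbb R^3$ of ions with charges $q(x)=\pm1$, such that distinct ions satisfy
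$$|x-y|\ge1\ \text{ if } q(x)\ne q(y),\qquad |x-y|\ge\sqrt2\ \text{ if } q(x)=q(y).\tag{1.1}$$
Two ions at distance $1$ form a *bond*, and $\beta(X)$ is the number of bonds. The energy is
$$E(X)=-\beta(X)+\varepsilon U(X),\qquad U(X)=\sum_{\{x,y\}\subset X}\varphi_{q(x)q(y)}(|x-y|).\tag{1.2}$$
Let $L$ be $\mathbb Z^3$ with charges $q(w)=(-1)^{w_1+w_2+w_3}$. A *rock salt lattice* is an isometric copy of $L$.

The main results are Theorems 2.3 and 5.4. The first states that every configuration of $N$ ions satisfies
$$\beta(X)\le 3N-3N^{2/3},\tag{1.3}$$
with equality exactly when $X$ is a cubic block of a rock salt lattice. The second states that for small $\varepsilon$,
$$\inf_{\#X=N}E(X)=(-3+\varepsilon W)N+N^{2/3}\min_{|\Omega|=1}\int_{\partial\Omega}\gamma(n)\,ds+o(N^{2/3}),\tag{1.4}$$
and that ground states approach a single crystal filling the minimizing region. It applies in two cases.

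**(a) Attractive interactions.** Here $\varphi_\pm\le0$ and $|\varphi_\pm(r)|\le Cr^{-p}$ for $r\ge1$, with $p>4$. This includes van der Waals forces. Then
$$W=\frac12\sum_{w\in L\setminus\{0\}}\varphi_{q(w)}(|w|),\qquad \gamma(n)=\frac12|n|_1-\frac\varepsilon4\sum_{w\in L\setminus\{0\}}|w\cdot n|\,\varphi_{q(w)}(|w|).\tag{1.5}$$

**(b) Coulomb interactions.** Here $\varphi_\pm(r)=\pm1/r$. Then $W=-M/2$, where $M=1.7475\ldots$ is the Madelung constant, and
$$\gamma(n)=\Big(\frac12+\varepsilon\kappa\Big)|n|_1,\qquad \kappa=\sum_{i,j\ge1\text{ odd}}\frac{\operatorname{sech}^2\big(\frac\pi2\sqrt{i^2+j^2}\big)}{\sqrt{i^2+j^2}}=0.0326\ldots\tag{1.6}$$
In this case the shape is a cube.

The density (1.5) is the one Rosakis [19] obtained for atoms constrained to the sites of a planar lattice, and which he proposed for the determination of the Wulff shape. He left open the effect of releasing that constraint in more than one dimension and with arbitrary interaction range. In the model (1.2) the ions may leave their sites, reconstruct the surface, or form several grains. Theorem 5.4 shows that none of this lowers the energy at surface order.

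Sharp results of this kind without a reference lattice go back to the planar theorems of Harborth [12] and of Heitmann and Radin [13]. Au Yeung, Friesecke and Schmidt [2] derived the corresponding Wulff shape; see [4] for a survey. The closest earlier result is that of Friedrich and Kreutz [10], who proved $\beta\le2N-2\sqrt N$ and crystallization for a class of planar ionic models. Their class contains the planar version of (1.2) with $\varepsilon=0$, whose polycrystals are studied in [15].

In three dimensions, Flatley and Theil [8] treat the bulk energy of a model with three-body terms. Wulff shapes are obtained in [6] for particles confined to a given lattice. Kreutz and Ziereis [14] derive polycrystal energies, given by cell formulas, for a class of rigid interactions. I know of no published three-dimensional counterpart of (1.3) or (1.4) for freely placed ions.

The difficulty is that a polycrystal can be rounder than a cube while exposing only cheap facets, and ions can form bonds across its grain boundaries. The planar proofs rest on Euler's formula. Proofs of the Wulff inequality by transport [7], and their discrete relatives [11, 18], use the Wulff shape as target, so they are tied to one orientation. We use the Gaussian measure instead. It is a product measure in *every* orthonormal frame, so one transport map serves all grains at once.

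Section 2 proves (1.3). Section 3 shows that near equality forces a single crystal close to a cube. Section 4 shows that ions outside this crystal cost an amount proportional to their own surface. That linear estimate absorbs the long-range terms in Section 5.

The hard cores and the contact attraction are idealizations. Smooth potential wells are not treated, and the threshold for $\varepsilon$ is not explicit.

Throughout, $\ell=N^{1/3}$, $Q=[-\frac12,\frac12]^3$, and $c,C$ are positive constants that may change from line to line. We use Wulff's theorem in the following form [9]. If $K$ is a convex body with support function $h_K$, then every set $\Omega$ of finite perimeter and finite positive volume satisfies
$$\int_{\partial\Omega}h_K(n)\,ds\ge3|K|^{1/3}|\Omega|^{2/3},$$
with equality only for translates of dilates of $K$.

## 2. Counting Bonds without a Lattice

If $x$ and $x+v$ are bonded, we call $v$ a bond at $x$. By (1.1), the bonds at an ion are *non-acute*: any two have nonpositive inner product. The following fact is classical.

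**Lemma 2.1.** *Let $v_1,\dots,v_k$ be non-acute unit vectors in $\mathbb R^d$. For each $\xi$, at most $d$ of them satisfy $\xi\cdot v_j>0$. Hence $k\le2d$, and $k=2d$ only if they consist of an orthonormal basis and its negatives.*

*Proof.* Write a linear relation among the vectors with $\xi\cdot v_j>0$ as $z=\sum_Ia_iv_i=\sum_Ja_jv_j$, with $I,J$ disjoint and the coefficients positive. Then $|z|^2\le0$, and $\xi\cdot z=0$ forces $I=J=\emptyset$. So these vectors are independent.

If $k=2d$, their number is $d$ for every generic $\xi$. It would jump as $\xi$ crosses $v_j^\perp$, unless $-v_j$ is in the family. A vector non-acute to both $\pm v_j$ is orthogonal to $v_j$. ∎

Thus each ion has at most six bonds. The number of missing bonds is
$$D(X)=6\,\#X-2\beta(X).$$
If $X$ is the disjoint union of $S$ and $T$, and $k$ bonds join them, then
$$D(X)=D(S)+D(T)-2k,\qquad k\le D(T).\tag{2.1}$$
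Let $g$ denote the standard Gaussian measure.

**Lemma 2.2.** *Let $d\le3$, let $v_1,\dots,v_k\in\mathbb R^d$ be non-acute unit vectors, and let $H_j=\{p:p\cdot v_j>t_j\}$ with $t_j\in\mathbb R$. If $P=\mathbb R^d\setminus\bigcup H_j$ is nonempty, then*
$$d\,g(P)^{1/d}+\sum_jg(H_j)\le d.\tag{2.2}$$
*If equality holds and $g(P)>0$, any two of the $v_j$ are orthogonal or opposite.*

*Proof.* Let $Z(p)$ be the number of $H_j$ containing $p$. If $y\in P$ and $p\in H_j$, then $(p-y)\cdot v_j>0$. So $Z\le d$ by Lemma 2.1, and $\sum g(H_j)\le d$.

For $d=1$ the $H_j$ are disjoint and equality holds. For $d=2,3$ we use induction on $d$ and $k$, the case $k=0$ being trivial.

The left side of (2.2) is continuous in $t\in[-\infty,\infty]^k$. Let $t$ maximize it over the closure of $\{t\in\mathbb R^k:P\neq\emptyset\}$. If $g(P)=0$, we are done. If $g(P)>0$ and some $t_j=\infty$, we discard $H_j$. Otherwise $t$ is an interior critical point and $g(P)=a^d$ with $0<a<1$. Differentiating in $t_j$ shows that $P\cap\partial H_j$ has measure $a^{d-1}$ for the standard Gaussian measure of the hyperplane $\partial H_j$.

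For $y\in\partial H_j$, let $Z_j(y)$ count the other half-spaces containing $y$. Their traces on $\partial H_j$ are empty, or are half-spaces with normals $v_i-(v_i\cdot v_j)v_j$. These normals are again non-acute. With respect to the Gaussian measure of $\partial H_j$, we therefore have
$$Z_j\le d-1,\qquad \mathbb P(Z_j=0)=a^{d-1},\qquad \mathbb EZ_j\le(d-1)(1-a),$$
the last by induction. Now
$$\frac1{1+Z_j}=\frac12+\frac12\mathbf 1_{Z_j=0}\quad(d=2),\qquad \frac1{1+Z_j}=\frac23-\frac{Z_j}6+\frac13\mathbf 1_{Z_j=0}\quad(d=3).$$
In both cases $\mathbb E(1+Z_j)^{-1}\ge(1+\dots+a^{d-1})/d$.

Every $p\in H_j$ has the form $y+sv_j$ with $y\in\partial H_j$ and $s>0$. Since $v_i\cdot v_j\le0$, we have $Z(p)\le1+Z_j(y)$. The Gaussian measure is a product in $(y,s)$, so
$$1-a^d=\sum_j\int_{H_j}\frac{dg}{Z}\ \ge\ \frac{1-a^d}{d(1-a)}\sum_jg(H_j).$$
This proves (2.2).

A case of equality with $g(P)>0$ is itself an interior maximum, so the computation applies to it. If $-1<v_i\cdot v_j<0$, then $Z(p)<1+Z_j(y)$ on a set of positive measure, and the inequality is strict. ∎

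**Theorem 2.3.** *Every configuration of $N$ ions satisfies $D(X)\ge6N^{2/3}$, which is (1.3). Equality holds if and only if $\ell$ is an integer and $X$ is an $\ell\times\ell\times\ell$ block of a rock salt lattice.*

*Proof.* There are numbers $u_x$, $x\in X$, such that each cell
$$C_x=\{p:\ p\cdot x-u_x\ge p\cdot y-u_y\text{ for all }y\in X\}$$
has Gaussian measure $1/N$; compare [1]. Indeed, the convex function
$$u\mapsto\int\max_x(p\cdot x-u_x)\,dg(p)+\frac1N\sum_xu_x$$
is unchanged by adding a constant to $u$. It is at least the mean of $u$ minus the minimum of $u$, so it has a minimizer. Its partial derivatives are $1/N-g(C_x)$.

For bonded $x,y$, let $H_{xy}=\{p:p\cdot(y-x)>u_y-u_x\}$. Then $g(H_{xy})+g(H_{yx})=1$. The set $P_x=\mathbb R^3\setminus\bigcup_yH_{xy}$ contains $C_x$, so Lemma 2.2 gives
$$\Delta_x:=3-\frac3\ell-\sum_yg(H_{xy})\ge0.$$
Summing over $x$,
$$\tfrac12D(X)-3\ell^2=\sum_x\Delta_x\ge0.\tag{2.3}$$

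A cubic block gives equality. Conversely, suppose equality holds and $N>1$. Then $\ell^2$ is rational, so $\ell$ is an integer. Also $P_x=C_x$ for every $x$. By Lemma 2.2, $P_x$ is a product of three intervals in some orthonormal frame. Their Gaussian measures have sum $3/\ell$ and product $1/\ell^3$, so each equals $1/\ell$.

The facets of $C_x$ correspond to the bonds $xy$, and the facet for $xy$ is $C_x\cap C_y$. This set is also a facet of $C_y$. It is a product of two proper intervals, so it determines the frame. Since the cells tile space, the bond graph is connected and all frames coincide.

Along a row of bonds the intervals are adjacent, and the row continues as long as an endpoint is finite. So the intervals are those of the partition of $\mathbb R$ into $\ell$ parts of equal Gaussian measure. The cells are therefore the $\ell^3$ products of these intervals. Adjacent cells belong to ions that differ by a unit frame vector and have opposite charges. ∎

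**Remark 1.** Fill the prism $\{1,\dots,\lfloor\ell\rfloor\}^2\times\mathbb N\subset L$ with $N$ ions, layer by layer and row by row. The resulting set $R_N$ is a union of at most three boxes, and $D(R_N)=6\ell^2+O(\ell)$. So the maximal number of bonds is $3N-3N^{2/3}+O(N^{1/3})$ for all $N$.

**Remark 2.** The proof of (1.3) uses only angles. It applies to every straight-line graph in $\mathbb R^3$ whose edges are non-acute at each vertex, whatever their lengths.

## 3. The Shape of Configurations with Few Missing Bonds

Call an ion *deficient* if it has fewer than six bonds, and *interior* if no deficient ion lies within distance $5$ of it. At most $CD(X)$ ions are not interior.

If $y$ and $y+z$ are unlike ions and $v\neq z$ is a bond at $y$, then (1.1) gives
$$z\cdot v\le\tfrac12(|z|^2-1).\tag{3.1}$$

**Lemma 3.1.** *If $x$ is interior, then $X$ coincides in $B_3(x)$ with a unique rock salt lattice $L_x$. Interior ions at distance at most $2$ have the same lattice. If $x\in X$, $y\in\mathbb R^3$, and no deficient ion is within distance $7$ of the segment $[x,y]$, then $X$ coincides with $L_x$ in $B_2(y)$.*

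*Proof.* Let $v$ be a bond at an ion $y$, and suppose $y$ and its neighbors have six bonds. Choose bonds $u$ at $y$ and $u'$ at $y+v$, orthogonal to $v$ and at an angle of at most $45^\circ$. The unlike ions $y+u$ and $y+v+u'$ differ by a vector $z$ with
$$|z|^2=1+|u-u'|^2\le3-\sqrt2.$$
If they were not bonded, (3.1) for the six bonds at $y+u$ would give $|z|^2\le\frac34(|z|^2-1)^2$, that is, $|z|^2\ge3$. Hence $u=u'$, and $y$ and $y+v$ have the same bond directions.

Following lattice paths from $x$, we find that all sites within distance $4$ are occupied. No other ion fits in $B_3(x)$, because every point is within $\sqrt3/2<1$ of a site. This gives the first two assertions. For the third, move along the segment in steps of length at most $1/4$ and apply them to the nearest sites. ∎

For $S\subset L$, put $\hat S=\ell^{-1}(S+Q)$. Then $D(S)=\ell^2\int_{\partial\hat S}|n|_1\,ds$.

**Proposition 3.2.** *If $\#X_N=N$ and $D(X_N)\le(6+o(1))N^{2/3}$, then after suitable rigid motions*
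$$\#\big(X_N\,\triangle\,(L\cap\ell Q)\big)=o(N).$$

*Proof.* It suffices to prove this along a subsequence of any given subsequence. We drop the index $N$.

*A large grain.* Group the interior ions according to their lattices $L_x$. A bond leaving a group $G$ ends at a non-interior ion. So $\sum_G6(\#G)^{2/3}\le\sum_GD(G)\le C\ell^2$, while $\sum_G\#G\ge N-C\ell^2$. Some group therefore has $\#G\ge cN$. Move its lattice onto $L$.

The sets $\hat G$ have bounded perimeter and volume in $[c,1]$. By the isoperimetric inequality on unit cubes, we may translate them so that they converge in $L^1_{\rm loc}$ to a set $\Omega$ of positive measure. We may also assume that $N^{-1}\sum_{x\in X}\delta_{x/\ell}$ converges vaguely to a measure $\mu$. This measure has bounded density, and $\mu\ge\mathbf 1_\Omega$. Let $A$ be the interior of the convex hull of its support.

*For compact $A'\subset A$, only $o(\ell^2)$ deficient ions lie in $\ell A'$.* Choose finitely many points of the support whose convex hull contains $A'$ in its interior, and small balls about them. For some $\delta>0$ and large $N$, each dilated ball contains more than $\delta N$ ions. Moreover, for every $z\in A'$ and unit $\theta$, one of the balls lies in $\{y:\theta\cdot(y-z)>\delta\}$.

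Choose $\rho$ with $g(\mathbb R^3\setminus B_\rho)<\delta$. Fewer than $\delta N$ cells $C_y$ miss $B_\rho$. Hence, given $x\in X\cap\ell A'$ and $p\in C_x$, there are an ion $y$ and a point $p'\in C_y\cap B_\rho$ with
$$|y-x|\le C\ell,\qquad p\cdot(y-x)\ge\delta\ell|p|.$$
The definition of the cells gives $p\cdot(y-x)\le p'\cdot(y-x)$. Thus $|p|\le C$.

For each neighbor $y$ of $x$ we have $H_{xy}\subset\{p+\xi:\xi\cdot(y-x)>0\}$. At most three bonds at $x$ have positive product with $\xi$. If $x$ is deficient, at most two do so for one of $\pm\xi$, hence for at least half of the $\xi\in B_1$. The Gaussian density is bounded below on $p+B_1$, so $\Delta_x\ge c-3/\ell$. The assertion follows from (2.3).

*The limit is a cube.* The perimeter of $\hat G$ now tends to zero locally in $A$. So $\Omega=A$ up to a null set, and this convex set of finite volume is bounded. If an ion is not in $G$, the nearest site of $L$ is not in $G$ either. Hence $\mu=\mathbf 1_A$.

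Outside $\bar A$ the measure $\mu$ vanishes. By averaging, some sphere enclosing $\ell A$, of radius $O(\ell)$, is crossed by $o(\ell^2)$ bonds. Applying Theorem 2.3 on both sides of it gives $|A|^{2/3}+(1-|A|)^{2/3}\le1$. So $|A|=1$.

Finally, let $A'\subset A$ be a convex body. By Lemma 2.1, a vertex of the convex hull of a configuration has at most three bonds, so removing it does not increase $D$. Repeated removal gives
$$D(X)\ge D(X\cap\ell A')\ge D(G\cap\ell A')-o(\ell^2).$$
By lower semicontinuity, $\int_{\partial A'}|n|_1\,ds\le6$. Letting $A'$ increase to $A$ and using Wulff's theorem, we find that $A$ is a translate of $Q$. ∎

## 4. The Cost of Leaving the Lattice

For an ion $x$ and a direction $\xi$, let $i(x,\xi)\le3$ be the number of bonds $v$ at $x$ with $\xi\cdot v<0$. For $\sigma\in\{\pm1\}^3$, let $m_\sigma(x)$ be the average of $3-i(x,\xi)$ over the unit vectors $\xi$ of the octant with signs $\sigma$.

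Let $S(X)$ be the set of ions that are vertices of a unit cube of $L$ fully occupied by $X$, with the correct charges.

**Lemma 4.1.** *There are absolute constants $c,R>0$ with the following property. If $x\in S(X)$ is bonded to an ion outside $S(X)$, then for every $\sigma$ some ion $y\in B_R(x)$ has $m_\sigma(y)\ge c$.*

*Proof.* By symmetry, take $x=0$ and $\sigma=\mathbf 1=(1,1,1)$. Suppose the lemma fails for configurations $X_j$, with $c=1/j$ and $R=j$. Pass to a subsequence along which the positions converge locally and the bond graph is eventually constant on bounded sets.

In the limit, "bond" will mean a limit of bonds. The limit satisfies (1.1), and $i(y,\xi)=3$ for every ion $y$ and every generic $\xi$ in the positive octant. Call a unit vector *positive* if all its coordinates are $\ge0$, *negative* if all are $\le0$, and *mixed* otherwise.

(i) *Each ion has a frame $\pm f_1,\pm f_2,\pm f_3$, orthonormal, such that every frame vector that is not positive is a bond.* If $v$ is a mixed bond, the plane $v^\perp$ crosses the open octant, so $-v$ is a bond too. The number of mixed pairs plus the number of negative bonds is therefore three. A mixed pair is orthogonal to all other bonds, and two negative bonds are orthogonal. These three axes form the frame.

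(ii) *Unlike ions $y,y+z$ with $|z|^2\le1.6$ are bonded.* Suppose not. Write $|z|^2=1+2\tau$, so that $0\le\tau\le0.3$. Exchanging the ions if necessary, assume $z\cdot\mathbf 1\le0$.

Write $z=\sum z_if_i$ in the frame at $y$, with $z_i\ge0$, and let $I=\{i:z_i>\tau\}$. For $i\in I$, (3.1) shows that $f_i$ is not a bond. So $f_i$ is positive and $f_i\cdot\mathbf 1\ge1$. Also $\sum_Iz_i^2\ge1+2\tau-3\tau^2\ge1$. There are at most two remaining indices, and they satisfy $\sum(f_i\cdot\mathbf 1)^2\le2$. Hence $z\cdot\mathbf 1\ge1-2\tau>0$, a contradiction.

(iii) *Ions joined by a mixed bond $v$ have the same frame.* Both frames contain $v$. Choose vectors $u,u'$ of the two frames, orthogonal to $v$ and at an angle of at most $45^\circ$. If one of them is positive, neither of $-u,-u'$ is. So we may assume both are bonds. Their endpoints are unlike ions at squared distance $1+|u-u'|^2<1.6$, and (ii) gives $u=u'$.

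(iv) Call an ion *aligned* if it has no mixed bond. Its frame is then the coordinate frame, and $-e_1,-e_2,-e_3$ are bonds. The vertices of an occupied lattice cube are aligned, since a mixed pair would be orthogonal to all three axes. So the translates of such a cube by each $-e_i$ are also occupied. In particular, the cube $\{-1,0\}^3$ is occupied. It is linked to the original cube at $0$ by a chain of occupied cubes with common faces.

(v) *If $y$ is aligned and $v\ne-e_1,-e_2,-e_3$ is a bond at $y$, then $y+v$ is aligned and $v$ is one of the $e_i$.* The vector $v$ is positive, so $-v$ is a negative frame vector at $y+v$. Suppose $y+v$ had a mixed bond $u$. By (iii) and (i), $-v$ would be a bond at $y+v+u$. Then $y+u$ would be an ion, bonded to $y$ by (ii), which is impossible. So $y+v$ has the coordinate frame, and this frame contains $v$.

Now consider the limit of the offending neighbor of $0$. Either it lies in $\{-1,0\}^3$, or by (v) we may assume it is $e_3$. In the second case, $e_3-e_1$ and $e_3-e_2$ are ions. The first is bonded to $-e_1$ by (ii), hence aligned by (v). So $\{-1,0\}^2\times\{0,1\}$ is occupied.

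In either case, the neighbor is linked to the original cube by a finite chain of cubes, all of whose edges are bonds. The same bond graph is present in $X_j$ for large $j$.

In any configuration, a cycle $x_1x_2x_3x_4$ of bonds is a unit square. This follows from (1.1) and the identity
$$4=|x_1-x_3|^2+|x_2-x_4|^2+|x_1+x_3-x_2-x_4|^2.$$
So each cube of the chain in $X_j$ is an exact unit cube, and all of them lie in $L$. The neighbor belongs to $S(X_j)$, a contradiction. ∎

Let $s^0(x)$ be twice the nearest point to $x$ in $Q$. For $S\subset L$ and a vector field $s$, define
$$\mathcal F(S,s)=\sum_{x\in S}\ \sum_{\substack{|e|=1\\x+e\in L\setminus S}}s(x/\ell)\cdot e.$$
This is the flux of $s$ through the boundary of $S$. Equivalently, it is the sum of $s_i((x+e_i)/\ell)-s_i(x/\ell)$ over the bonds $\{x,x+e_i\}$ of $S$. In particular $\mathcal F(S,s^0)\ge0$.

**Proposition 4.2.** *There are absolute constants $\delta_0,\eta,c_0,C>0$ with the following property. Let $\delta\le\delta_0$, let $N\ge N_0(\delta)$, and suppose $\#X=N$ and $\#(X\triangle(L\cap\ell Q))\le\delta N$. Then $X$ is a disjoint union $S\cup T$, with $S\subset L\cap B_{3\ell}$ and $\#T\le C\delta N$, such that*
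$$D(X)\ge\mathcal F(S,s)+c_0D(T)\tag{4.1}$$
*for every $s:\mathbb R^3\to[-1,1]^3$ with $|s-s^0|\le\eta$ on $B_4$.*

*Proof.* *Removal of distant ions.* Let $V_j$ be the number of ions with $|x|>2\ell+j$. At most $6(V_j-V_{j+1})$ bonds join these ions to the rest. If this bound exceeded $V_j^{2/3}$ for all integers $0\le j\le\ell$, then $V_j^{1/3}$ would decrease by at least $1/18$ at each step. For small $\delta_0$ this contradicts $V_0\le\delta N$.

So a sphere of radius between $2\ell$ and $3\ell$ splits $X$ into an inner part $X'$ and an outer part $X''$, joined by at most $(\#X'')^{2/3}$ bonds. By (2.1) and Theorem 2.3,
$$D(X)\ge D(X')+\tfrac23D(X'').\tag{4.2}$$
Put $S=S(X')$, $T'=X'\setminus S$ and $T=T'\cup X''$. Then $\#T\le C\delta N$ and $D(T)\le D(T')+D(X'')$.

*An identity.* Let $\nu_x$ be the probability measure on directions that is uniform on each octant $\sigma$ and gives it weight $\prod_i\frac12(1+\sigma_is_i^0(x/\ell))$. For a configuration $Y$, let
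$$m_Y(x)=\int(3-i(x,\xi))\,d\nu_x(\xi),$$
computed with the bonds of $Y$. For generic $\xi$, the number of missing bonds at $x$ is $2(3-i(x,\xi))+\sum_y\operatorname{sgn}\xi\cdot(x-y)$, where $y$ runs over the neighbors of $x$. Hence
$$D(Y)=2\sum_{x\in Y}m_Y(x)+\sum_{\text{bonds }xy}\theta_{xy},\qquad \theta_{xy}=\int\operatorname{sgn}\xi\cdot(x-y)\,d(\nu_x-\nu_y).\tag{4.3}$$
The number $\theta_{xy}$ does not depend on $Y$, and $|\theta_{xy}|\le C/\ell$. For $Y=S$ we have
$$2m_S(x)=\sum_{\substack{|e|=1\\x+e\in L\setminus S}}\big(1-s^0(x/\ell)\cdot e\big).\tag{4.4}$$

*The gain.* Let $k$ be the number of bonds between $S$ and $T'$. Let $\mathcal N$ be the set of ions of $X'$ within distance $R$ of their endpoints in $S$. Then $\#\mathcal N\le Ck\le CD(T')$. Put
$$\Sigma=\sum_{x\in\mathcal N\cup T'}m_{X'}(x).$$
At each such endpoint, some octant has weight at least $1/8$. For large $N$ it has weight at least $1/16$ throughout the ball of radius $R$. Lemma 4.1 therefore gives $k\le C\Sigma$.

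Applying (4.3) to $T'$ gives
$$D(T')\le2\Sigma+2k+C\,\#T'/\ell.$$
By Theorem 2.3, $\#T'/\ell\le C\delta^{1/3}D(T')$. So $\Sigma\ge cD(T')$ if $\delta_0$ is small.

On $S\setminus\mathcal N$ we have $m_{X'}=m_S$. Subtracting (4.3) for $S$ from (4.3) for $X'$, and decreasing $\delta_0$ again, we obtain
$$D(X')\ge D(S)-2\sum_{x\in S\cap\mathcal N}m_S(x)+cD(T').$$
Finally, $D(S)-\mathcal F(S,s)$ is a sum of nonnegative terms $1-s\cdot e$. Keep only those with $x\in\mathcal N$. By (4.4), they add up to at least $2\sum_{S\cap\mathcal N}m_S-6\eta\,\#\mathcal N$. For small $\eta$, the last two estimates and (4.2) give (4.1). ∎

## 5. Surface Energy for Interactions of Unrestricted Range

For summable potentials, let $W$ be as in (1.5) and put $\tilde U(X)=U(X)-W\,\#X$. For $S\subset L$ we count bonds as in [19]. With $N_w(S)=\#\{x\in S:x+w\notin S\}$,
$$\tilde U(S)=-\frac12\sum_{w\ne0}\varphi_{q(w)}(|w|)N_w(S),\qquad D(S)=\sum_{|e|=1}N_e(S),\qquad N_w(S)\le|w|_1D(S).\tag{5.1}$$

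**Lemma 5.1.** *Suppose $|\varphi_\pm(r)|\le Cr^{-p}$ for $r\ge1$, with $p>4$ and no restriction on signs. Then $|\tilde U(X)|\le CD(X)$ for every configuration. If $X$ is the disjoint union of $S$ and $T$, then $|\tilde U(X)-\tilde U(S)|\le CD(T)$.*

*Proof.* Call a segment *blocked* if it passes within distance $7$ of a deficient ion. For each $x\in X$, let $A_x$ be a set of points with mutual distances at least $1$. We claim that
$$\sum_{x\in X}\ \sum_{\substack{y\in A_x\\ [x,y]\text{ blocked}}}(1+|x-y|)^{-p}\le CD(X).\tag{5.2}$$
Fix a deficient ion $z$. There are $O((1+j)^2)$ ions $x$ with $j\le|x-z|<j+1$. For each, consider the $y\in A_x$ with $r\le|x-y|<r+1$ whose segment is blocked by $z$. There are $O((1+r)^2/(1+j)^2)$ of them, and none unless $j\le r+8$. This gives $O((1+r)^3)$ pairs for each $r$, and (5.2) follows since $p>4$.

For an interior ion $x$, compare its interaction with $X$ to its interaction with $L_x$. By Lemma 3.1, the terms with unblocked segments cancel. The remaining terms are bounded by (5.2), and each non-interior ion contributes $O(1)$. This proves the first estimate.

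A segment from $x\in T$ to $y\in S$ is always blocked in the configuration $T$. Otherwise Lemma 3.1 would place an ion of $T$ within distance $\sqrt3/2$ of $y$. So (5.2), applied to $T$, bounds the interaction between $S$ and $T$ by $CD(T)$. Since also $|\tilde U(T)|\le CD(T)$, the second estimate follows. ∎

The next lemma is the transport proof of Wulff's inequality [7], with control of the vector field near the cube.

**Lemma 5.2.** *There is $\delta_1>0$ with the following property. Let $\Omega\subset B_4$ satisfy $|\Omega\triangle Q|\le\delta_1$. Let $K=[-1,1]^3+Z$, where $Z\subset B_{\delta_1}$ is compact and convex. For each $\alpha>0$ there are smooth fields $s:\mathbb R^3\to[-1,1]^3$ and $z:\mathbb R^3\to Z$ such that $|s-s^0|\le\eta$ on $B_4$ and*
$$\int_\Omega\operatorname{div}(s+z)\,dx\ge3|K|^{1/3}|\Omega|^{2/3}-\alpha.$$

*Proof.* We use the theorems of Brenier and McCann [5, 17]. There is a convex function $\psi$ on $\mathbb R^3$, with subgradients in $K$, whose gradient maps the uniform probability on $\Omega$ to that on $K$. This gradient is unique almost everywhere in $\Omega$, and there the pointwise Hessian has determinant $|K|/|\Omega|$. So the distributional Laplacian is nonnegative, and it is at least $3(|K|/|\Omega|)^{1/3}$ on $\Omega$.

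Split $\nabla\psi$ measurably into a part in $[-1,1]^3$ and a part in $Z$, and mollify both at a small scale. This gives the integral inequality.

It remains to show that $\nabla\psi\to s^0$ locally uniformly as $\delta_1\to0$. After normalization, the functions $\psi$ converge along subsequences to a convex function $\psi_0$ with subgradients in $[-1,1]^3$. By uniqueness, $\nabla\psi_0(y)=2y$ on $Q$.

Let $2y_0$ be a subgradient of $\psi_0$ at $x$, so that $y_0\in Q$. Monotonicity gives $(y_0-y)\cdot(x-y)\ge0$ for all $y\in Q$. Letting $y$ tend to $y_0$ along segments shows that $y_0$ is the nearest point to $x$ in $Q$. Thus $\psi_0$ is $C^1$ with gradient $s^0$. Subgradients of convex functions converge locally uniformly when the limit is $C^1$. ∎

The Coulomb potential is not summable. We replace it from below by a summable one, using an Ewald splitting. The positivity of theta functions used here also underlies the proof of Born's conjecture in [3].

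**Lemma 5.3.** *Let $U$ be the Coulomb energy. There is a rapidly decreasing function $\varphi_*$ such that the quantity $\tilde U_*$ associated with the potentials $\pm\varphi_*$ has the following properties.*

*(i) $U(X)+\frac M2\#X\ge\tilde U_*(X)$ for every configuration.*

*(ii) If $S\subset L$, $\#S\le N$ and $D(S)\le C\ell^2$, then $\tilde U_*(S)\ge6\kappa(\#S)^{2/3}-o(\ell^2)$.*

*(iii) The sets $R_N$ of Remark 1 satisfy $U(R_N)+\frac M2N=6\kappa\ell^2+o(\ell^2)$.*

*Proof.* Let $\vartheta_t(k)=\sum_{j\in\mathbb Z}(-1)^je^{-t^2j^2+ijk}$. Jacobi's product formula gives $\vartheta_t(k)\ge\vartheta_t(0)>0$. We use the standard representations
$$\frac1r=\frac2{\sqrt\pi}\int_0^\infty e^{-t^2r^2}dt,\qquad M=\frac2{\sqrt\pi}\int_0^\infty\big(1-\vartheta_t(0)^3\big)dt.$$
For $S\subset L$, they give
$$2U(S)+M\#S=\int_{[0,2\pi]^3}\omega(k)\,|\widehat{\mathbf 1_S}(k)|^2\frac{dk}{(2\pi)^3},\qquad \omega(k)=\frac2{\sqrt\pi}\int_0^\infty\Big[\prod_i\vartheta_t(k_i)-\vartheta_t(0)^3\Big]dt.$$
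Expanding the product in the nonnegative differences $\vartheta_t(k_i)-\vartheta_t(0)$ shows that
$$\omega(k)\ge\sum_i\omega(k_ie_i),\qquad \omega(ke_1)=2\sum_{r\ge1}(-1)^{r+1}J_r|1-e^{irk}|^2.\tag{5.3}$$
Here, by Poisson summation,
$$J_r=\frac1{\sqrt\pi}\int_0^\infty\vartheta_t(0)^2e^{-t^2r^2}dt=4\sum_{i,j\ge1\text{ odd}}\frac{e^{-\pi r\sqrt{i^2+j^2}}}{\sqrt{i^2+j^2}}.$$
Hence $J_{r+1}\le J_r/80$ and $\sum_r(-1)^{r+1}rJ_r=\kappa\le J_1$.

Poisson summation also gives $\vartheta_t(k)\ge\sqrt\pi\,t^{-1}e^{-(k-\pi)^2/4t^2}$. Integrating over $t\le1$, we find $\omega(k)\ge4\pi|k-\pi\mathbf 1|^{-2}-C$.

Fix a large constant $a$. Take a smooth radial function $0\le\chi\le1$ that equals $1$ near $0$ and is supported in $|k|<a^{-1/2}$. Define $V$ by
$$\hat V(k)=4\pi\chi(k)\big(|k|^{-2}-a\big)\ge0,$$
and put $\varphi_*=1/r-V$. The Fourier transform of $\varphi_*$ is smooth and equals $4\pi|k|^{-2}$ for large $k$. So $\varphi_*$ decreases rapidly.

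Let $\omega_*=\omega-\hat V(\cdot-\pi\mathbf 1)$. It equals $\omega$ near the coordinate axes, and it is at least $4\pi a-C$ wherever it differs from $\omega$. For large $a$ it therefore satisfies (5.3) as well. Its Fourier coefficients are $q(w)\varphi_*(|w|)$ for $w\ne0$, and $M-V(0)$ for $w=0$. Since $\omega_*(0)=0$, the constant $W$ for $\pm\varphi_*$ is $(V(0)-M)/2$. Consequently
$$U(X)+\frac M2\#X=\tilde U_*(X)+\frac12\sum_{x,y\in X}q(x)q(y)V(x-y).\tag{5.4}$$
The last term is nonnegative, which proves (i).

By (5.3) for $\omega_*$, the quantity $\tilde U_*(S)$ is at least the sum, over all lattice lines parallel to an axis, of
$$\sum_{r\ge1}(-1)^{r+1}J_r\,\#\big(I\triangle(I+r)\big),$$
where $I\subset\mathbb Z$ is the trace of $S$ on the line. If $I$ consists of $j$ intervals, this is at least $2j(J_1-\sum_{r\ge2}rJ_r)\ge1.9\,jJ_1$. It is thus nonnegative, and it is at least $2\kappa$ when $j\ge2$. For a single interval, it tends to $2\kappa$ as the length tends to infinity.

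Delete the ions on lines that contain fewer than $\log N$ ions. This removes $O(\ell^2\log N)$ ions. By the Loomis–Whitney inequality [16], the number of lines meeting a lattice set $S'$ is at least $3(\#S')^{2/3}$. Applied to the remaining set, this proves (ii).

Since $R_N$ is a union of three boxes, $\widehat{\mathbf 1_{R_N}}$ is bounded near $\pi\mathbf 1$, uniformly in $N$. So the last term in (5.4) is $O(1)$. For each $w$ we have $N_w(R_N)=|w|_1\ell^2+o(\ell^2)$. Comparing Fourier coefficients on the axis gives
$$\sum_{w:\,w_1=r}q(w)\varphi_*(|w|)=2(-1)^rJ_{|r|}\qquad(r\ne0).$$
Now (5.1) and dominated convergence give (iii). ∎

We can now prove the second main result. Let $\Omega_*$ be the dilate of unit volume of the Wulff set $\{x:x\cdot n\le\gamma(n)\text{ for all unit }n\}$.

**Theorem 5.4.** *In each of the cases (a) and (b) there is $\varepsilon_0>0$ such that (1.4) holds for $0\le\varepsilon\le\varepsilon_0$. Suppose $\#X_N=N$ and $E(X_N)$ exceeds the infimum by $o(N^{2/3})$. Then after suitable rigid motions,*
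$$\#\big(X_N\,\triangle\,(L\cap N^{1/3}\Omega_*)\big)=o(N).$$
*Moreover, $X_N=S_N\cup T_N$ with $S_N\subset L$ and $D(T_N)=o(N^{2/3})$.*

*Proof.* Put $\Gamma=2\int_{\partial\Omega_*}\gamma\,ds=6+O(\varepsilon)$. In case (a), let $Z$ be the convex set with support function
$$h_Z(n)=\frac\varepsilon2\sum_{w\ne0}|w\cdot n|\,|\varphi_{q(w)}(|w|)|.$$
In case (b), let $Z=\{0\}$ and write $\tilde U$ for $\tilde U_*$. With $K=[-1,1]^3+Z$, we have $\Gamma=3|K|^{1/3}$ in case (a), and $\Gamma=3|K|^{1/3}+12\varepsilon\kappa$ in case (b). In both cases,
$$2\big[E(X)-(-3+\varepsilon W)N\big]\ge D(X)+2\varepsilon\tilde U(X),\tag{5.5}$$
with equality in case (a).

*Upper bound.* In case (b), use $R_N$ and Lemma 5.3(iii).

In case (a), let $S$ consist of the first $N$ sites reached by growing dilates of $\Omega_*$, with ties broken lexicographically. Then $S$ is the intersection of $L$ with a convex set. Each lattice line parallel to $w$ contributes at most $\gcd(w)$ to $N_w(S)$. The number of such lines per unit area of $w^\perp$ is $|w|/\gcd(w)$. Hence
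$$\limsup_{N\to\infty}\ell^{-2}N_w(S)\le\frac12\int_{\partial\Omega_*}|w\cdot n|\,ds.$$
By (5.1) and dominated convergence, the left side of (5.5) is at most $(\Gamma+o(1))\ell^2$.

*Reduction to one lattice.* Let $X=X_N$ be as in the statement. It suffices to argue along subsequences. The upper bound, (5.5) and Lemma 5.1 give $D(X)\le(6+C\varepsilon+o(1))\ell^2$.

Fix a small $\delta$. For $\varepsilon_0$ small and $N$ large, the hypothesis of Proposition 4.2 holds after a rigid motion. Otherwise a diagonal sequence would contradict Proposition 3.2. Write $X=S\cup T$ accordingly.

Taking $s=s^0$ in (4.1) gives $D(T)\le C\ell^2$, and then (2.1) gives $D(S)\le C\ell^2$. Along a subsequence,
$$\hat S\to\Omega\ \text{ in }L^1,\qquad D(T)/\ell^2\to\tau,\qquad \#T/N\to t.$$
Here $|\Omega|=1-t$ and $|\Omega\triangle Q|\le C\delta$. Also $t\le C\delta$, and $6t^{2/3}\le\tau$ by Theorem 2.3.

*Lower bound.* For $\delta$ and $\varepsilon_0$ small, take $s,z$ from Lemma 5.2. Since $s$ is smooth, $\ell^{-2}\mathcal F(S,s)\to\int_\Omega\operatorname{div}s\,dx$. So (4.1) gives
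$$\liminf\ell^{-2}D(X)\ge\int_\Omega\operatorname{div}s\,dx+c_0\tau.$$

In case (a), $\ell^{-2}N_w(S)$ is half the $L^1$ norm of the difference quotient $\ell\,[\mathbf 1_{\hat S}(\cdot+w/\ell)-\mathbf 1_{\hat S}]$. Its lower limit is thus at least $\frac12\int_{\partial\Omega}|w\cdot n|\,ds$. By (5.1) and Fatou's lemma,
$$\liminf2\varepsilon\ell^{-2}\tilde U(S)\ge\int_{\partial\Omega}h_Z(n)\,ds\ge\int_\Omega\operatorname{div}z\,dx.\tag{5.6}$$
In case (b), Lemma 5.3(ii) bounds this lower limit from below by $12\varepsilon\kappa|\Omega|^{2/3}$.

By Lemma 5.1, $\tilde U(X)\ge\tilde U(S)-CD(T)$. Adding these estimates and letting $\alpha\to0$ in Lemma 5.2, we obtain in both cases
$$\liminf\ell^{-2}\big[D(X)+2\varepsilon\tilde U(X)\big]\ge\Gamma(1-t)^{2/3}+(c_0-C\varepsilon)\tau.$$
Now $(1-t)^{2/3}\ge1-t$ and $t\le C\delta^{1/3}\tau$. For $\delta$ and $\varepsilon_0$ small, the right side is at least $\Gamma+c_0\tau/2$. Together with the upper bound, this proves (1.4) and shows that $\tau=t=0$.

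*Shape.* Since $\tau=0$, (2.1) gives $D(X)\ge D(S)-o(\ell^2)$. Use this in (5.5), together with lower semicontinuity of the perimeter and either the first inequality of (5.6) or Lemma 5.3(ii). The result is
$$\int_{\partial\Omega}h_K(n)\,ds\le3|K|^{1/3},\qquad|\Omega|=1.$$
By Wulff's theorem, $\Omega$ is a translate of $\Omega_*$. A lattice translation centers it. ∎

**Remark 3.** The conclusion $D(T_N)=o(N^{2/3})$ excludes more than a second grain of positive volume. By (2.1), only $o(N^{2/3})$ bonds join the main crystal to any other ion. So no layer of displaced ions can be bonded to a positive fraction of its surface.
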